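# Large Scaling-Critical Data for the Landau Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness of the spatially inhomogeneous Landau equation with $-d\le\gamma\le-2$ for large data of scaling-critical regularity. The datum need not be bounded, continuous, or close to a Maxwellian. It is dominated by a Lipschitz function of arbitrary size plus a measure whose kinetic averages have a small Riesz potential. Up to velocity weights, finiteness of this potential is necessary. In the Coulomb case, every vacuum-free datum in a weighted space $L^{3/2,1}_vL^\infty_x$ is admissible. Uniqueness is new even for bounded data. The proof rests on kernel bounds for measurable coefficients, and velocity averaging takes the place of smallness in the difference estimate.

**Keywords:** Landau equation, critical spaces, large data, uniqueness, velocity averaging

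## 1 Introduction

The subject of this paper is the Landau equation on $\mathbb R^d_x\times\mathbb R^d_v$,

$$\partial_tF+v\cdot\nabla_xF=\operatorname{div}_v\big(A[F]\nabla_vF-b[F]F\big),\qquad F|_{t=0}=F_0\ge0.\tag{1.1}$$

With $\star$ denoting convolution in $v$, the coefficients are

$$A[f]=a\star f,\qquad b[f]=\operatorname{div}_vA[f],\qquad c[f]=-\operatorname{div}_vb[f],\qquad a(w)=|w|^{\gamma+2}\Big(\mathrm{Id}-\frac{w\otimes w}{|w|^2}\Big).$$

The right-hand side of (1.1) also equals $A[F]:\nabla_v^2F+c[F]F$. We work in the range

$$d\ge3,\qquad -d\le\gamma\le-2,\qquad \kappa:=-\gamma-2,$$

which contains the Coulomb case $d=3$, $\gamma=-3$. The equation is invariant under $F\mapsto\lambda^{d-\kappa}F(\lambda^2t,\lambda^3x,\lambda v)$, and so is the supremum of the potential $|v|^{-\kappa}\star F$.

Chen, Nguyen and Yang [CNY, Theorem 1.2] obtained well-posedness at this scaling. Their data are $F_0=\mu+f_0$, where $\mu$ is the standard Maxwellian and the norm

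$$\|f_0\|_{\rm cr}=\sup_{x,v,v_0}\langle x,v\rangle^{\varkappa_1}\langle v\rangle^{\varkappa_2}\langle v_0\rangle\int_{[w]_{v_0}\le1}[w]_{v_0}^{-\kappa}\sup_{|y|\le1}|f_0(x+y,v+w)|\,dw\tag{1.2}$$

is small. Here $[w]_{v_0}=|w|+|w\cdot v_0|$. Besides smallness, (1.2) imposes two restrictions. The supremum in $y$ is taken before the integral, and the supremum in $v_0$ excludes singularities along hyperplanes. We remove both, and we allow large data far from equilibrium.

### 1.1 Main results

Set

$$\nu=\frac{d-\kappa}2,\qquad k_0=\kappa+2,\qquad m=d\kappa+2,\qquad k_*=2(d+1)\kappa+9.$$

For a function $f(x,v)$, $j\ge0$ and $0<t\le1$, define

$$\|f\|_j=\operatorname*{ess\,sup}_x\sup_v\int|v-u|^{-\kappa}\langle u\rangle^j|f(x,u)|\,du,\qquad \|f\|_{j,t}=\|f\|_j+t^\nu\|\langle v\rangle^jf\|_{L^\infty}.$$

For a Radon measure $h$ on $\mathbb R^{2d}$, the kinetic average and the data norm are

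$$\mathsf M_th(x,v)=t^{-2d}h\big(\{(x',v'):|x-x'-tv'|<t^{3/2},\ |v-v'|<t^{1/2}\}\big),\qquad [h]_{j,\tau}=\sup_{0<t\le\tau}\big\|\mathsf M_t|h|\big\|_j .$$

The quantity $\sup_{t>0}\|\mathsf M_t|h|\|_0$ is exactly scale invariant. Let $\mathcal D$ be the set of bounded nonnegative Lipschitz functions on $\mathbb R^{2d}$ that vanish for large $|v|$.

A *weak solution* is a distributional solution that lies in $L^\infty_tL^2_{x,v}$, with velocity gradient in $L^2$, on compact subsets of $(0,T]\times\mathbb R^{2d}$. Its *trace* is its limit in distributions as $t\downarrow0$. For $T\le1$, let $\mathcal S_T(L)$ consist of the nonnegative weak solutions of (1.1) such that

$$\sup_{0<t\le T}\|F(t)\|_{k_0,t}\le L,\qquad A[F]\ge L^{-1}\mathsf a(v),\qquad\text{where }\ \mathsf a(v)=\langle v\rangle^\gamma\big(\langle v\rangle^2\mathrm{Id}-v\otimes v\big).$$

Put $\mathcal S_T=\bigcup_{L\ge1}\mathcal S_T(L)$. Dependence of constants on $d,\gamma,k$ is not displayed.

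**Theorem 1.1 (Local well-posedness for large critical data).** *Let $k\ge k_*$, $N\ge1$ and $\sigma\in(0,1]$. There is $L_0=L_0(N,\sigma)$ such that, for every $L\ge L_0$, some $\varepsilon=\varepsilon(N,\sigma,L)>0$ has the following property. Let $F_0$ and $h$ be nonnegative Radon measures, $g\in\mathcal D$ and $\tau\in(0,1]$. Assume that*

$$F_0\le g+h,\qquad \|g\|_k\le N,\qquad [h]_{k,\tau}\le\varepsilon,\tag{1.3}$$

*and that for every $x_0\in\mathbb R^d$ there is $v_0\in B_{1/\sigma}$ with*

$$F_0+h\ge\sigma\quad\text{on }B_\sigma(x_0)\times B_\sigma(v_0).\tag{1.4}$$

*Then there are $T=T(N,\sigma,L,g,\tau)\in(0,\tau]$ and $C=C(N,\sigma,L)$ for which the following hold.*

*(i) There is $F\in\mathcal S_T(L_0)$ with trace $F_0$. It is classical for $t>0$, and $t^{j/2}\|\nabla_v^jF(t)\|_{k_0,t}\le C$ for $j=0,1,2$.*

*(ii) Let $T'\le T$, and let $F,G\in\mathcal S_{T'}(L)$ have traces $F_0,G_0\le g+h$. Then*

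$$\sup_{0<t\le T'}\|F(t)-G(t)\|_{k_0,t}\le C\,[F_0-G_0]_{k,T'}.$$

*In particular, the solution is unique in $\mathcal S_T(L)$.*

The threshold $\varepsilon$ depends on $g$ only through the critical bound $N$. This yields a theorem with no smallness assumption, either on the datum or on the competing solution.

**Corollary 1.2 (Large data).** *Let $k\ge k_*$. Let $H\ge0$ belong to the Lorentz space $L^{d/(d-\kappa),1}(\mathbb R^d)$, and let $V:\mathbb R^d\to\mathbb R^d$ be bounded and Lipschitz. Suppose that*

$$0\le F_0(x,v)\le\langle v\rangle^{-k}H\big(v-V(x)\big)$$

*and that (1.4) holds with $h=0$ for some $\sigma$. Then, for some $T>0$, there is $F\in\mathcal S_T$ with trace $F_0$. Every element of $\mathcal S_{T'}$, $T'\le T$, with this trace coincides with $F$.*

In particular, this applies to every measurable $F_0\le M\langle v\rangle^{-K}$ satisfying (1.4), if $K>k_*+d-\kappa$. In the Coulomb case the condition is $K>19$. For solutions bounded by a multiple of $\langle v\rangle^{-K}$, the lower bound on $A[F]$ follows from a positive lower bound on the mass density [S].

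Near $\mu$, the solution enters the scope of the long-time theory of [CNY] after a fixed time.

**Corollary 1.3 (Global continuation).** *Let $\varkappa_1\ge10d$, $\varkappa_2>40(10d+\varkappa_1)^2$ and $k=2\varkappa_1+\varkappa_2+m$. If $F_0=\mu+f_0$ is a nonnegative measure and $\varepsilon_1:=[\langle x\rangle^{\varkappa_1}f_0]_{k,1}$ is small enough, then the solution extends to all times, and*

$$\|\langle v\rangle^{\varkappa_2/2}(F(t)-\mu)\|_{L^\infty}\le C\varepsilon_1t^{-d/2}\qquad(t\ge2).$$

**Remark 1.4 (The norm is necessary).** By Lemma 2.3, the trace of any $F\in\mathcal S_T(L)$ satisfies $[F_0]_{k_0,T}\le C(L)$. So, apart from the weight, no weaker norm than ours can accommodate solutions with these critical bounds.

**Remark 1.5 (Comparison with (1.2)).** If $\varkappa_2>k+d$, then $[f_0]_{k,1}\le C\|f_0\|_{\rm cr}$. Indeed, by Lemma 2.1(c) it suffices to bound $\|f_0(x-tv,v)\|_k$. Cover velocity space by unit balls, one of them centered at the pole of the potential, and apply (1.2) with $v_0=0$ on each ball.

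The weights of [CNY] satisfy this condition for $k=k_*$. Their small data satisfy (1.3)–(1.4) with $g$ a truncation of $\mu$ and $h=|f_0|+\mu-g$. The inclusion is strict:

- For every $\lambda>0$, the datum $(1+\lambda|v_1|^{-1/d})\mu$ falls under Corollary 1.2. Its perturbation has infinite norm (1.2), as one sees by letting $v_0\to\infty$ along $e_1$.
- For small $\lambda>0$, Theorem 1.1 applies to the measure $\mu+\lambda\mu\,\delta(v_1-x_1)$. The potential of its singular part is bounded under free transport because $\kappa<d-1$.

**Remark 1.6 (Scope).** The theorem of [CNY] also covers the non-cutoff Boltzmann equation and the Landau exponents $-d-2<\gamma<-d$. Neither case is treated here, and we do not reprove their higher derivative estimates. The long-time estimate behind Corollary 1.3 is quoted from [CNY]. Nothing else below depends on that paper.

The proof has three parts. First, we bound solutions of the linear equation by a kinetic kernel, using only the size and ellipticity of the coefficients. No coefficient is frozen, so no closeness to $\mu$ is needed. Second, the constant in this bound depends on the ellipticity, which prevents a direct large-data bootstrap. We therefore show that $g$ evolves almost by free transport, so that the constant multiplies only small terms.

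Third, the difference of two solutions is driven by a flux of critical size, whose part associated with $g$ is not small. By velocity averaging, this part produces a diffusion matrix that is small in mean square. Inserting that information once more into the Duhamel formula gives smallness in the critical norm.

**Related works.** Perturbative solutions near a Maxwellian are constructed in [Guo, CM, DLSS]. For large data in dimension three, Henderson, Snelson and Tarfulea [HST] proved existence for bounded, polynomially decaying data, allowing vacuum regions. Their uniqueness theorem requires Hölder continuity and no vacuum, and they left the general question open. Henderson and Wang [HW] weakened the velocity regularity to a logarithmic modulus.

The strongest previous uniqueness result known to us is due to Wang [W]. It covers $-3\le\gamma<0$ and needs ellipticity for only one of the two solutions, but both must be uniformly continuous up to $t=0$. A related result with added viscosity is in [AGS]. Corollary 1.2 removes continuity, and also boundedness, for $\gamma\le-2$. For the homogeneous Coulomb equation, see [F] for bounded solutions and [GGL, HJL] for critical or nearly critical data. The space $L^{3/2}$ of [GGL] is larger than $L^{3/2,1}$.

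Several tools have precedents. Norms defined through a linear evolution, and the splitting of critical data into a regular and a small part, are familiar from the Navier–Stokes theory [K, KT]. Aronson-type bounds for kinetic equations with measurable coefficients appear in [LP, AIN]. The anisotropic change of variables is from [CSS]. Duality with a backward equation is also the basis of [W], where smallness comes from uniform continuity.

Section 2 contains the linear estimates. Section 3 proves Theorem 1.1 and its corollaries.

## 2 Collision geometry and kinetic kernel bounds

### 2.1 Notation

- We write $z=(x,v)$, $Y=\partial_t+v\cdot\nabla_x$ and $f^t(x,v)=f(x-tv,v)$. The operators $\nabla$ and $\operatorname{div}$ act in $v$. All times are at most $1$, and $\operatorname{avg}_Q$ is the mean over $Q$.
- We set $m_1=m+k_0/2$ and $m_2=m_1+1$. Then $k_*=k_0+m_1+m_2$.
- The cylinder $Q_R(t_0,z_0)$ is defined by $-R^2<t-t_0\le0$, $|x-x_0-(t-t_0)v_0|<R^3$ and $|v-v_0|<R$. The cylinder $Q_R^+(t_0,z_0)$ has $0\le t-t_0<R^2$ instead. The default center is the origin.
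- We use the kernel
$$\mathsf P_t(z,z')=t^{-2d}e^{-\theta\varrho_t(z,z')},\qquad\varrho_t(z,z')=\frac{|x-x'-tv'|}{t^{3/2}}+\frac{|v-v'|}{t^{1/2}},$$
and write $\mathsf P_th(z)=\int\mathsf P_t(z,z')\,dh(z')$. The numerical constant $\theta>0$ may decrease from the left to the right of an inequality. This happens only finitely many times.

**Lemma 2.1.** *Let $h\ge0$.*

*(a) For $j\in\mathbb R$, $\langle v\rangle^j\mathsf P_t(z,z')\le C\mathsf P_t(z,z')\langle v'\rangle^j$. Also $\mathsf P_{t_1}\mathsf P_{t_2}h\le C\mathsf P_{t_1+t_2}h$.*

*(b) Let $t/2\le t_1\le2t$. If $|v_1-v|\le Ct^{1/2}$ and $|x_1-x-(t_1-t)v|\le Ct^{3/2}$, then $\mathsf P_{t_1}(z_1,z')\le C\mathsf P_t(z,z')$. If $|v_1-v'|\le Ct^{1/2}$ and $|x_1-x'-(t-t_1)v'|\le Ct^{3/2}$, then $\mathsf P_{t_1}(z,z_1)\le C\mathsf P_t(z,z')$.*

*(c) One has $\mathsf M_th\le C\mathsf P_th$ and, for $j\ge0$, $\|\mathsf P_th\|_{j,t}\le C\|\mathsf M_th\|_j$. If $h$ is a function, then $\|\mathsf M_th\|_j\le C\|h^t\|_j$.*

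**Proof.** The weight inequality follows from $|v-v'|\le\varrho_t$. For $t=t_1+t_2$,

$$x-x'-tv'=(x-x''-t_1v'')+(x''-x'-t_2v')+t_1(v''-v').$$

Hence $\varrho_t(z,z')\le\varrho_{t_1}(z,z'')+2\varrho_{t_2}(z'',z')$. Use half of the exponential decay for this inequality, and integrate the factor with the smaller time. This proves (a). In (b), the same identity gives $\varrho_t\le C\varrho_{t_1}+C$.

Both $\mathsf M_th$ and $\mathsf P_th$ are convolutions of the freely transported measure $h^t$. Put $E_t(y,\xi)=t^{-2d}\exp(-\theta t^{-3/2}|y|-\theta t^{-1/2}|\xi|)$. Comparing the kernels gives

$$\mathsf M_th\le C\mathsf P_th\le CE_t*\mathsf M_th.$$

Minkowski's inequality yields the bounds in $\|\cdot\|_j$. The supremum bound follows from

$$t^\nu\langle v\rangle^jE_t(y,v-u)\le Ct^{-3d/2}e^{-\theta t^{-3/2}|y|}\,|v-u|^{-\kappa}\langle u\rangle^j.\qquad\blacksquare$$

### 2.2 Bounds for the coefficients

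We have $e\cdot\mathsf a(v)e=\langle v\rangle^\gamma(|e|^2+|v\wedge e|^2)$. Consequently

$$\langle v\rangle^{-k_0}\mathrm{Id}\le\mathsf a(v)\le\mathrm{Id},\qquad\det\mathsf a(v)=\langle v\rangle^{-m},$$

and $\mathsf a(v)$ is comparable to $\mathsf a(v_0)$ when $|v-v_0|\le1$.

**Lemma 2.2.** *For $0<t\le1$,*

$$A[|f|]\le C_0\|f\|_{k_0}\,\mathsf a,\qquad t^{1/2}\langle v\rangle^{k_0/2}|\nabla A[f]|+t|c[f]|\le C\|f\|_{k_0,t}.$$

*Moreover, $A[\mathbf 1_{B_{\sigma/2}(v_0)}]\ge c_\sigma\mathsf a$ for $|v_0|\le1/\sigma$, with $c_\sigma>0$.*

**Proof.** We use $e\cdot a(v-u)e=|v-u|^\gamma|(v-u)\wedge e|^2$. Where $|v-u|\ge\langle v\rangle/2$, this is at most $C\langle u\rangle^2e\cdot\mathsf a(v)e$, and $\int\langle u\rangle^2|f|\,du\le\|f\|_{k_0}$. On the complement, $\langle u\rangle\ge\langle v\rangle/2$, so the contribution is at most $C\langle v\rangle^{-k_0}\|f\|_{k_0}|e|^2$.

Next, $|\nabla A[f]|\le C|\cdot|^{-\kappa-1}\star|f|$. Split the integral into $|v-u|<\sqrt t$, $\sqrt t\le|v-u|<\langle v\rangle/2$, and the rest. The three parts are bounded by constant multiples of

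$$\langle v\rangle^{-k_0}t^{\nu-1/2}\|\langle v\rangle^{k_0}f\|_{L^\infty},\qquad\langle v\rangle^{-k_0}t^{-1/2}\|f\|_{k_0},\qquad\langle v\rangle^{1-k_0}\|f\|_{k_0}.$$

This suffices because $k_0\ge2$. If $\gamma>-d$, then $c[f]=C|\cdot|^{-\kappa-2}\star f$, and the same splitting applies. If $\gamma=-d$, then $c[f]=Cf$ and $\nu=1$.

Finally, on the ball $B_{\sigma/2}(v_0)$ we have $|v-u|^\gamma\ge c_\sigma\langle v\rangle^\gamma$. The mean of $|(v-u)\wedge e|^2$ over this ball is $|(v-v_0)\wedge e|^2+c_d\sigma^2|e|^2$. ∎

In particular, if $|f|\le f_1+f_2$, then

$$t^{1/2}\langle v\rangle^{k_0/2}|b[f]|+t|c[f]|\le C\big(t^{1/2}\|f_1\|_{k_0,1}+\|f_2\|_{k_0,t}\big).\tag{2.1}$$

For $\Lambda\ge1$ and $\delta\le\Lambda$, let $\mathfrak C_T(\Lambda,\delta)$ be the class of measurable symmetric matrices $A$ on $(0,T]\times\mathbb R^{2d}$ for which, with $b=\operatorname{div}A$ and $c=-\operatorname{div}b$,

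$$\Lambda^{-1}\mathsf a\le A\le\Lambda\mathsf a,\qquad t^{1/2}\langle v\rangle^{k_0/2}|b|+t|c|\le\delta .$$

We study the linear equation and its backward adjoint:

$$Yu=\operatorname{div}(A\nabla u-bu)+\operatorname{div}J=\nabla^2:(Au)-2\operatorname{div}(bu)+\operatorname{div}J,\tag{2.2}$$

$$-Y\phi=\operatorname{div}(A\nabla\phi)+b\cdot\nabla\phi=A:\nabla^2\phi+2b\cdot\nabla\phi.\tag{2.3}$$

For the rest of this section, constants may depend on $\Lambda$, but not on $\delta$ or $T$.

### 2.3 Local estimates and the change of variables

We use three known results. In the first two, $\Lambda^{-1}\mathrm{Id}\le A\le\Lambda\,\mathrm{Id}$ and $|B|,|c|\le\Lambda$.

**(R1)** ([GIMV]; [GM, Theorem 7 and Proposition 12].) A weak solution of $Yu=\operatorname{div}(A\nabla u)+B\cdot\nabla u+cu$ in $Q_1$ satisfies $\|u\|_{C^{\alpha_0}(Q_{1/2})}\le C\|u\|_{L^1(Q_1)}$. Here $\alpha_0\in(0,1)$ and $C$ depend only on $d,\Lambda$. (To include $cu$, apply the supremum bound to $e^{-\Lambda t}|u|$, and then regard $cu$ as a bounded source.)

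**(R2)** ([HW, Theorem 1.1], with interpolation in $v$.) Let $u$ be a smooth solution of $Yu=A:\nabla^2u+cu$ in $Q_1$, where $A$ and $c$ have norm at most $\Lambda$ in $L^\infty_tC^\alpha_{x,v}$. Then $\nabla u$ is bounded, and $\nabla^2u$ is bounded in $L^\infty_tC^{\alpha/3}_{x,v}$, on $Q_{1/2}$ by $C\|u\|_{L^\infty(Q_1)}$. No regularity of the coefficients in time enters the constant.

**(R3)** ([DL].) Let $Yu=\nabla^2:H_2+\operatorname{div}H_1+H_0$, with $u,H_i\in L^2(\mathbb R^{1+2d})$. For $\zeta\in C_c^\infty(\mathbb R^d)$, the $H^{1/6}_{t,x}$ norm of $\int u\zeta\,dv$ is at most $C_\zeta$ times the sum of these $L^2$ norms.

Given $(t_0,z_0)$ and $R\le1$, put $S=\mathsf a(v_0)^{1/2}$ and

$$\mathcal T(t,x,v)=\big(t_0+R^2t,\ x_0+R^2tv_0+R^3Sx,\ v_0+RSv\big).$$

This map sends $Q_1$ into $Q_R(t_0,z_0)$ and $Q_1^+$ into $Q_R^+(t_0,z_0)$. Its Jacobian is $R^{4d+2}\langle v_0\rangle^{-m}$, and $|S^{-1}|=\langle v_0\rangle^{k_0/2}$. Composition with $\mathcal T$ preserves the form of the equations and replaces $(A,b,c)$ by

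$$(S^{-1}AS^{-1},\ RS^{-1}b,\ R^2c).$$

For $A\in\mathfrak C_T(\Lambda,\delta)$, the new matrix is elliptic on the unit cylinders, uniformly in $v_0$. The new drift and potential are bounded by $C\delta R(t_0+R^2t)^{-1/2}$ and $\delta R^2(t_0+R^2t)^{-1}$, respectively.

### 2.4 Pointwise estimates for the linear equation

On $[s,T]$ with $s>0$, the coefficients are bounded and $|b\cdot\xi|^2\le C_sA\xi\cdot\xi$. For data in $L^2$ and compactly supported $J\in L^2$, the energy method gives a unique solution of (2.2) in $C_tL^2$ with $A^{1/2}\nabla u\in L^2$. We call it the *$L^2$ solution*. It is nonnegative if the datum is nonnegative and $J=0$. The same statements hold for (2.3). Energy identities are justified by mollifying in $(t,x)$, which commutes with $Y$.

Let $\mathcal X_T$ be the class of functions with $\sup_{0<t\le T}\|u(t)\|_{0,t}<\infty$. Such functions are bounded for $t\ge s>0$, and their masses on unit balls of phase space are bounded uniformly in $t$.

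**Lemma 2.3.** *Let $A\in\mathfrak C_T(\Lambda,\Lambda)$, and let $u\ge0$ solve (2.2) with $J=0$ on $(s,t]$. Suppose either that $s>0$ and $u$ is an $L^2$ solution, or that $s=0$ and $u\in\mathcal X_T$ has trace $u(0)$. Then*

$$u(t)\le C\langle v\rangle^m\mathsf P_{t-s}u(s).$$

*If $s=0$, then also $\|\mathsf M_tu(0)\|_j\le C\|u(t)\|_j$ for $j\ge0$.*

**Proof.** Fix $z$, set $\ell=t-s$, and define

$$\varphi(r,z')=\exp\Big(-\big(1+\ell^{-3}|x-x'-(t-r)v'|^2+\ell^{-1}|v-v'|^2\big)^{1/2}\Big).$$

In the variables $(r,z')$ we have $Y\varphi=0$, $|\nabla\varphi|\le C\ell^{-1/2}\varphi$ and $|\nabla^2\varphi|\le C\ell^{-1}\varphi$. Therefore

$$\Big|\frac d{dr}\int u\varphi\Big|=\Big|\int u\,(A:\nabla^2\varphi+2b\cdot\nabla\varphi)\Big|\le C\big(\ell^{-1}+(\ell r)^{-1/2}\big)\int u\varphi .$$

The factor on the right has bounded integral over $(s,t)$. Hence $\int u(r)\varphi(r)$ is comparable to $\int u(s)\varphi(s)$ for all $r\in(s,t]$. When $s=0$, the uniform local mass bound justifies passing to the trace.

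Use $\mathcal T$ centered at $(t,z)$ with $R^2=\ell/2$. On $\mathcal T(Q_1)$ we have $r\ge R^2$, and $\varphi$ is bounded below. So (R1) gives

$$u(t,z)\le C\langle v\rangle^m\ell^{-2d}\sup_r\int u(r)\varphi(r)\le C\langle v\rangle^m\mathsf P_\ell u(s)(z).$$

For $s=0$, the reverse comparison gives $\mathsf M_tu(0)\le Ct^{-2d}\int u(t)\varphi(t)\le CE_t*u(t)$. Minkowski's inequality completes the proof. ∎

Fix $t$ and $0\le\psi\in C_c^\infty(\mathbb R^{2d})$, and let $\phi$ be the $L^2$ solution of (2.3) with $\phi(t)=\psi$. For $L^2$ solutions of (2.2) and $0<s<t$,

$$\int u(t)\psi=\int u(s)\phi(s)-\int_s^t\!\!\int J\cdot\nabla\phi .\tag{2.4}$$

Together with Lemma 2.3, this gives

$$0\le\phi(s,z')\le C\int\mathsf P_{t-s}(z,z')\langle v\rangle^m\psi(z)\,dz.\tag{2.5}$$

Thus $\phi$ decays exponentially in $z'$. By the local energy inequality, so do the local $L^2$ norms of $\nabla\phi$. Inserting a cutoff $\chi(z'/n)$ and letting $n\to\infty$, we see that (2.4) also holds for bounded weak solutions with bounded $J$. In particular, bounded solutions on $[s,T]$ are determined by their data.

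We need regularity of $\phi$ down to $s=0$, where the drift is singular.

**Lemma 2.4.** *There are $\delta_0,\alpha\in(0,1)$, depending on $\Lambda$, such that if $A\in\mathfrak C_T(\Lambda,\delta_0)$, $0<r\le R\le1$ and $0<s<s+R^2\le t$, then*

$$\operatorname*{osc}_{Q_r^+(s,z')}\phi\le C\langle v'\rangle\,(r/R)^\alpha\sup_{Q_R^+(s,z')}\phi .$$

**Proof.** Pass to the variables $\mathcal T$ centered at $(s,z')$, and denote the new time again by $t$. On $Q_1^+$ the matrix is uniformly elliptic and $|b|\le C\delta_0t^{-1/2}$. These conditions are invariant under kinetic dilations. We claim that, for a small $\eta$ and $\delta_0=\eta$,

$$0\le\phi\le1\ \text{ on }Q_1^+\quad\Longrightarrow\quad\operatorname*{osc}_{Q_\eta^+}\phi\le\tfrac12.$$

For $t\ge\eta^2$ the drift is bounded independently of $\eta$. Apply (R1), after reversing $t$ and $x$, in $Q^+_{1/2}(\eta^2,0)$. With $\phi_0=\phi(\eta^2,0)$, we find $\rho\in(0,1/4)$, independent of $\eta$, such that $|\phi(\eta^2,z)-\phi_0|\le1/8$ for $|z|\le\rho$. Put

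$$q=\rho^{-2}\big(|x+(\eta^2-t)v|^2+|v|^2\big),\qquad\Psi=\tfrac18+q+C'\rho^{-2}(\eta-\sqrt t).$$

On $\{0\le t\le\eta^2,\ q\le1\}$ we have $Yq=0$ and $|A:\nabla^2q+2b\cdot\nabla q|\le C\rho^{-2}t^{-1/2}$. Hence $\Psi$ is a supersolution of (2.3) when $C'$ is large. It dominates $|\phi-\phi_0|$ at $t=\eta^2$ and near $q=1$. The weak maximum principle gives

$$|\phi-\phi_0|\le\Psi\le\tfrac18+C\rho^{-2}\eta\qquad\text{on }Q_\eta^+.$$

This proves the claim for small $\eta$.

Iteration gives an oscillation decay exponent $\alpha$, which we may take at most $2/k_0$. Finally, $Q_r^+(s,z')\subset\mathcal T(Q^+_{r'})$ with $r'=\langle v'\rangle^{k_0/2}r/R$. If $r'\ge1$, the assertion is trivial. ∎

For $0<s<t$, define

$$r(s)=\tfrac14\min\{s,t-s\}^{1/2},\qquad\omega(s,t)=\frac1{\sqrt s\,r(s)}\Big(\frac{r(s)}{\sqrt{t-s}}\Big)^\alpha,\qquad J^\sharp(s,z)=\sqrt s\,\Big(\operatorname{avg}_{Q^+_{r(s)}(s,z)}|J|^2\Big)^{1/2}.$$

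We have $\omega\le Cs^{-1}(s/t)^{\alpha/2}$ for $s\le t/2$, and $\omega\le C(t(t-s))^{-1/2}$ for $s\ge t/2$. Thus

$$\int_0^t\omega\,ds\le C,\qquad\Big(\int_0^{\eta t}+\int_{(1-\eta)t}^t\Big)\omega\,ds\le C\eta^{\alpha/2}\quad(0<\eta<\tfrac12).\tag{2.6}$$

**Proposition 2.5.** *Let $A\in\mathfrak C_T(\Lambda,\delta_0)$.*

*(a) Let $u\in\mathcal X_T$ be a weak solution of (2.2) with trace $u_0$, where $J$ is bounded on $[s,T]\times\mathbb R^{2d}$ for each $s>0$. Then*

$$|u(t)|\le C\langle v\rangle^m\mathsf P_t|u_0|+C\langle v\rangle^{m_2}\int_0^t\omega(s,t)\,\mathsf P_{t-s}J^\sharp(s)\,ds.\tag{2.7}$$

*If $|J(s)|\le s^{-1/2}\mathsf P_sh$, the last term is at most $C\langle v\rangle^{m_2}\mathsf P_th$.*

*(b) If $|J(s)|\le s^{-1/2}\mathsf P_sh$ and $[u_0]_{m,T}+[h]_{m_2,T}<\infty$, there is exactly one such solution. It is nonnegative if $u_0\ge0$ and $J=0$.*

**Proof.** (a) Write $r=r(s)$. Apply the local energy inequality to $\phi$ minus a constant in $Q^+_{2r}(s,z')$. There $\langle v\rangle^{-k_0}/\Lambda\le A\le\Lambda$ and $|b\cdot\xi|^2\le Cr^{-2}A\xi\cdot\xi$, so

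$$\Big(\operatorname{avg}_{Q_r^+(s,z')}|\nabla\phi|^2\Big)^{1/2}\le C\langle v'\rangle^{k_0/2}r^{-1}\operatorname*{osc}_{Q^+_{2r}(s,z')}\phi .$$

Use Lemma 2.4 with $R=\sqrt{t-s}/2$, followed by (2.5) and Lemma 2.1(a),(b). The right-hand side is then at most

$$C\sqrt s\,\omega(s,t)\int\mathsf P_{t-s}(z,z')\langle v\rangle^{m_2}\psi(z)\,dz.$$

The radius $r(s)$ changes by at most a factor $2$ when $s$ changes by $r(s)^2$. Hence Fubini's theorem gives, for every $f\ge0$,

$$\int_0^t\!\!\int f\le C\int_0^t\!\!\int\operatorname{avg}_{Q^+_{r(s)}(s,z')}f\ dz'ds.$$

Take $f=|J||\nabla\phi|$ and apply Cauchy–Schwarz on each cylinder. It follows that $\int_0^t\!\int|J||\nabla\phi|$ is bounded by the pairing of $\psi$ with the last term of (2.7).

By Lemma 2.4, $\phi$ extends continuously to $s=0$, and it decays exponentially by (2.5). Since the local masses of $u(s)$ are uniformly bounded, $\int u(s)\phi(s)\to\int\phi(0)\,du_0$. Letting $s\downarrow0$ in (2.4) proves (2.7), because $\psi$ is arbitrary.

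If $|J(s)|\le s^{-1/2}\mathsf P_sh$, then $J^\sharp(s)\le C\mathsf P_sh$ by Lemma 2.1(b). The last assertion follows from Lemma 2.1(a) and (2.6).

(b) Uniqueness follows from (a). For existence, let $u^\eta$ be the $L^2$ solution on $[\eta,T]$ with datum $|B_1|^{-2}\mathbf 1_{|z|<1/\eta}\mathsf M_\eta u_0$ and flux $\mathbf 1_{|z|<1/\eta}J$. The argument of (a) gives

$$|u^\eta(t)|\le C\langle v\rangle^m\mathsf P_t|u_0|+C\langle v\rangle^{m_2}\mathsf P_th.$$

By Lemma 2.1(c) and the local energy inequality, a subsequence converges weakly to a weak solution in $\mathcal X_T$. For each test function $\zeta$, the second form of (2.2) gives

$$\Big|\frac d{dt}\int u^\eta\zeta\Big|\le C_\zeta t^{-1/2}.\tag{2.8}$$

So the limit has trace $u_0$. Nonnegativity passes to the limit. ∎

### 2.5 An averaging estimate

Fix $p=2k_0+d+1$, and set $\beta_u(t,x)=\sup_v\langle v\rangle^{-1}|A[u](t,x,v)|$.

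**Lemma 2.6.** *For each $M$ there is a function $\mathfrak o$, with $\mathfrak o(t)\to0$ as $t\downarrow0$, such that the following holds. If $u$ has trace zero and satisfies on $(0,t)$*

$$|u|\le M\langle v\rangle^{-p},\qquad Yu=\nabla^2:H_2+\operatorname{div}H_1,\qquad|H_2(s)|+\sqrt s\,|H_1(s)|\le M,$$

*then*

$$\sup_{x_0}\ t^{-d-1}\int_0^t\!\!\int_{B_t(x_0)}\beta_u^2\,dx\,ds\le\mathfrak o(t).$$

**Proof.** Take any sequence of such functions, with times $t_i\to0$ and centers $x_i$. Let $u_i(s,x,v)$ be the value of the $i$-th function at $(t_is,x_i+t_ix,v)$. We must show that $\beta_{u_i}\to0$ in $L^2((0,1)\times B_1)$.

The function $u_i$ solves an equation of the same form, with right-hand coefficients bounded by $Mt_i$ and $M(t_i/s)^{1/2}$. Testing with $\zeta(x-sv,v)$ and using the zero trace shows that $u_i\rightharpoonup0$. After localization, (R3) and Rellich's theorem give $\int u_i\zeta(v)\,dv\to0$ in $L^2_{\rm loc}$ for every $\zeta\in C_c^\infty$. By boundedness, the convergence holds in $L^2((0,1)\times B_1)$.

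For fixed $v$, approximate $a(v-\cdot)$ by test functions in $L^1(\langle w\rangle^{-p}dw)$. This gives $A[u_i](\cdot,\cdot,v)\to0$ in the same space. By Lemma 2.2, the matrices $A[u_i]$ are uniformly bounded and uniformly Lipschitz in $v$. So, up to an arbitrarily small error, the supremum defining $\beta_{u_i}$ can be taken over a fixed finite set of velocities. ∎

## 3 Local well-posedness and continuation

In this section $C$ may depend on $N,\sigma,L$, but not on $g,\delta,\varepsilon,T$. The constant $C_g$ may also depend on $g$.

For $g\in\mathcal D$ we have $\|g^t\|_k\le N+C_gt$. We always take $T\le\tau$ so small that $[g]_{k,T}\le CN$, and we take $\varepsilon\le1$. Note that $\mathsf P_tg$ decays faster than any power of $\langle v\rangle$, uniformly in $t$ and $x$.

### 3.1 Derivative estimates

**Lemma 3.1.** *Let $G\in\mathcal S_T(L)$ have trace $G_0$ with $[G_0]_{k,T}\le N'$. Then $G$ is classical for $t>0$, and*

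$$t^{j/2}|\nabla^jG(t)|\le C(L,N')\,\langle v\rangle^{m+jk_0/2}\,\mathsf P_tG_0,\qquad j=0,1,2.$$

**Proof.** By Lemma 2.2, $A[G]\in\mathfrak C_T(\Lambda,\Lambda)$ with $\Lambda=CL$. The case $j=0$ is therefore Lemma 2.3.

Use $\mathcal T$ centered at $(t,z)$ with $R^2=t/2$. By Lemma 2.1(b), $G\le C\langle v\rangle^m\mathsf P_tG_0(z)$ on $\mathcal T(Q_1)$. Consider an increment $(y,\xi)$ with

$$\Delta:=t^{-3/2}|y|+t^{-1/2}|\xi|\le C.$$

In the new variables its size is at most $C\langle v\rangle^{k_0/2}\Delta$. If it stays in $Q_{1/2}$, apply (R1). Otherwise, estimate the two values of $G$ separately. With $\alpha_1=\min\{\alpha_0,2/k_0\}$, both cases give

$$|G(t,x+y,v+\xi)-G(t,x,v)|\le C\Delta^{\alpha_1}\langle v\rangle^{m+1}\mathsf P_tG_0(x,v).$$

By Lemma 2.1(c), this difference has norm $\|\cdot\|_{k_0,t}$ at most $CN'\Delta^{\alpha_1}$.

The maps $A[\cdot]$ and $c[\cdot]$ commute with translations. By Lemma 2.2, the corresponding increment of $A[G]$ lies between $\pm CN'\Delta^{\alpha_1}\mathsf a(v)$, and that of $c[G]$ is at most $CN'\Delta^{\alpha_1}/t$. Hence the transformed coefficients are bounded in $L^\infty_tC^{\alpha_1}_{x,v}(Q_1)$, uniformly in $(t,z)$. Estimate (R2) and $|S^{-1}|=\langle v\rangle^{k_0/2}$ give the cases $j=1,2$.

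To justify the use of (R2), mollify $A[G]$ in all variables and solve (2.2), with $J=0$, from the datum $G(s)$ at a small time $s>0$. These solutions are obtained as limits of $L^2$ solutions, and they are uniformly bounded by Lemma 2.3. They are smooth by Hörmander's theorem [H]. By (R1) and uniqueness of bounded solutions, they converge locally uniformly to $G$. Mollification preserves the Hölder bounds of the coefficients, so (R2) passes to the limit. It also shows that $\nabla^2G$, and hence $YG$, is continuous. ∎

### 3.2 Construction of a solution

**Proof of Theorem 1.1(i).** With the constants of Lemma 2.2, set

$$\lambda=\sigma c_\sigma/2,\qquad\Lambda=\max\{C_0(N+1),\,2/\lambda,\,1\},\qquad L_0=\max\{N+1,\Lambda\}.$$

We choose $\delta\le\delta_0(\Lambda)$, then $\varepsilon$, then $T$. For $A\in\mathfrak C_T(\Lambda,\delta)$, let $Uu_0$ denote the solution of Proposition 2.5(b) with $J=0$.

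*Step 1: upper bound.* The function $Ug-g^t$ has trace zero and solves (2.2) with $J=A\nabla g^t-bg^t$. Since $g$ is Lipschitz, $g^s\le C\mathsf P_sg+C_g\sqrt s\,\mathbf 1_{|v|\le C_g}$. With $\zeta=\langle v\rangle^{-k-d-1}$, it follows that

$$|J(s)|\le Cs^{-1/2}\mathsf P_s(\delta g+C_g\sqrt T\zeta).$$

Proposition 2.5 therefore gives

$$|Ug-g^t|\le C\langle v\rangle^{m_2}\mathsf P_t(\delta g+C_g\sqrt T\zeta).\tag{3.1}$$

By positivity of $U$,

$$0\le UF_0\le Ug+Uh\le\overline G:=g^t+C\langle v\rangle^{m_2}\mathsf P_t(\delta g+h+C_g\sqrt T\zeta).$$

The function $\overline G$ does not depend on the choice of $A$. By Lemma 2.1(c), for small parameters,

$$\|\overline G(t)\|_{k_0,t}\le N+C(\delta+\varepsilon)+C_g\sqrt T\le N+1.\tag{3.2}$$

*Step 2: lower bound.* Fix $x_0$, and let $v_0$ be as in (1.4). Choose $\ell\in C_c^\infty(B_\sigma(x_0)\times B_\sigma(v_0))$ with $0\le\ell\le\sigma$, with $\ell=\sigma$ on the product of the half-radius balls, and with Lipschitz constant at most $C$. Then $F_0\ge\ell-h$.

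Apply (3.1) to $\ell$. For $t\le\sigma^2/4$ and $v\in B_{\sigma/2}(v_0)$ we have $\ell^t(x_0,v)=\sigma$, so

$$UF_0(t,x_0,v)\ge\sigma-C(\delta+\sqrt T)-C\langle v\rangle^m\mathsf P_th(x_0,v).$$

Make $C(\delta+\sqrt T)\le\sigma/2$. Since $UF_0\ge0$ everywhere, Lemma 2.2 gives

$$A[UF_0]\ge(\lambda-C\varepsilon)\,\mathsf a\ge\Lambda^{-1}\mathsf a .$$

*Step 3: fixed point.* Let $\mathcal K$ be the set of continuous functions $G$ on $(0,T]\times\mathbb R^{2d}$ with

$$0\le G\le\overline G,\qquad A[G]\ge\Lambda^{-1}\mathsf a.$$

It is convex, and it is closed under locally uniform convergence. It is nonempty by Steps 1–2, because $\mathsf a\in\mathfrak C_T(\Lambda,\delta)$ for small $T$.

For $G\in\mathcal K$, (3.2) gives $A[G]\le\Lambda\mathsf a$. Moreover, $\overline G\le f_1+C\langle v\rangle^{m_2}\mathsf P_th$ with $\|f_1\|_{k_0,1}\le C_g$. Hence (2.1) gives

$$t^{1/2}\langle v\rangle^{k_0/2}|b[G]|+t|c[G]|\le C_g\sqrt T+C\varepsilon\le\delta.$$

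Thus $A[G]\in\mathfrak C_T(\Lambda,\delta)$. Define $\Theta G=UF_0$ with this coefficient. By Steps 1–2, $\Theta$ maps $\mathcal K$ into itself, and its image is relatively compact by (R1).

If $G_i\to G$ in $\mathcal K$, then $A[G_i]$ and $b[G_i]$ converge pointwise by dominated convergence. By the local energy inequality, every limit point of $\Theta G_i$ is a weak solution with coefficient $A[G]$. It has trace $F_0$ by (2.8), so it equals $\Theta G$. Hence $\Theta$ is continuous.

The Schauder–Tychonoff theorem gives a fixed point $F$, and $F\in\mathcal S_T(L_0)$. The derivative bounds follow from Lemmas 3.1 and 2.1(c). ∎

### 3.3 Stability and uniqueness

**Proof of Theorem 1.1(ii).** We write $T$ for $T'$ and put

$$w=F-G,\qquad D=\sup_{0<t\le T}\|w(t)\|_{k_0,t}\le2L,\qquad D_0=[F_0-G_0]_{k,T}.$$

We may assume $D>0$. Let $n=m_1+m_2$, so that $k\ge k_0+n$.

By Lemma 3.1, $F\le C\langle v\rangle^m\mathsf P_t(g+h)$. As in Step 3 above, (2.1) shows that $A[F]\in\mathfrak C_T(\Lambda,\delta_0(\Lambda))$, with $\Lambda=CL$, once $\varepsilon$ and then $T$ are small. The difference $w$ solves (2.2) with $A=A[F]$ and

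$$J=A[w]\nabla G-b[w]G.$$

By Lemma 3.1,

$$|J(s)|\le Cs^{-1/2}\big(|A[w]|+\sqrt s\,|b[w]|\big)\langle v\rangle^{m_1}\mathsf P_s(g+h).\tag{3.3}$$

The factor in parentheses is at most $CD$, by Lemma 2.2.

*Step 1: splitting the flux.* Write $J=J_g+J_h$, where $J_g=J\,\mathsf P_sg/\mathsf P_s(g+h)$. Then $J_g$ and $J_h$ satisfy (3.3) with $g+h$ replaced by $g$ and by $h$, respectively. Let $w_g$ be the solution with trace zero and flux $J_g$, and put $w_*=w-w_g$. Proposition 2.5 gives

$$|w_g(t)|\le CD\langle v\rangle^n\mathsf P_tg\le C_gD\langle v\rangle^{-p},\qquad\|w_*(t)\|_{k_0,t}\le C(D_0+\varepsilon D).\tag{3.4}$$

By the second form of (2.2), $w_g/D$ satisfies the hypotheses of Lemma 2.6 with $M=C_g$. Let $\beta=\beta_{w_g/D}$, so that $\beta\le C_g$.

*Step 2: a second application of the Duhamel bound.* Estimate (3.4) gives $|b[w_g]|\le C_gD$. Therefore

$$|A[w]|+\sqrt s\,|b[w]|\le D\langle v\rangle\beta+D_1,\qquad D_1:=C(D_0+\varepsilon D)+C_g\sqrt T\,D.$$

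Insert this into the bound for $J_g$ and apply (2.7). By the rapid decay of $\mathsf P_sg$,

$$|w_g(t)|\le CD_1\langle v\rangle^n\mathsf P_tg+C_gD\,\mathcal I(t),\tag{3.5}$$

where

$$\mathcal I(t)=\int_0^t\omega(s,t)\,\mathsf P_{t-s}\big(\langle v\rangle^{-p}\tilde\beta(s)\big)\,ds,\qquad\tilde\beta(s,z)=\Big(\operatorname{avg}_{Q^+_{r(s)}(s,z)}\beta^2\Big)^{1/2}.$$

The first term in (3.5) has norm $\|\cdot\|_{k_0,t}$ at most $CD_1$. It is essential that this constant does not depend on $g$.

*Step 3: smallness of $\mathcal I$.* We claim that $\|\mathcal I(t)\|_{k_0,t}\to0$ as $t\downarrow0$, at a rate depending only on $N,L,g$. By (2.6), $\mathcal I\le C_g\langle v\rangle^{-p}$. So the supremum part of the norm is at most $C_gt^\nu$.

Integrating the kernel first in $v$ and then in $x'$ gives

$$\int\mathcal I(t,x,v)\,dv\le C\int_0^t\omega(s,t)\,\Xi(s)\,ds,\qquad\Xi(s)=\sup_{x_1}\int\langle v\rangle^{-p}\tilde\beta\big(s,x_1-(t-s)v,v\big)\,dv.$$

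Clearly $\Xi\le C_g$. Now let $\eta t\le s\le(1-\eta)t$ and $r=r(s)$. Since $\beta$ does not depend on $v$, Cauchy–Schwarz and the definition of $Q_r^+$ give

$$\Xi(s)^2\le C\sup_{x_2}\ r^{-2}\int_s^{s+r^2}\!\!\int\langle v\rangle^{-p}\beta\big(s_1,x_2-(t-s_1)v\big)^2\,dv\,ds_1.$$

Here $r^2\ge\eta t/16$ and $t-s_1\ge\eta t/2$. On the shell $\langle v\rangle\sim2^i$, change variables to $y=x_2-(t-s_1)v$. The image lies in $B_{C2^it}(x_2)$, which is covered by $C2^{id}$ balls of radius $t$. Lemma 2.6 yields

$$\Xi(s)^2\le C\eta^{-d-1}\mathfrak o(t)\sum_{i\ge0}2^{i(d-p)}\le C\eta^{-d-1}\mathfrak o(t).$$

Together with (2.6), this gives

$$\sup_x\int\mathcal I(t,x,v)\,dv\le C_g\eta^{\alpha/2}+C\eta^{-(d+1)/2}\mathfrak o(t)^{1/2}.$$

Since $\eta$ is arbitrary, the left-hand side tends to zero. Finally, for $0<\rho<1$,

$$\int|v-u|^{-\kappa}\langle u\rangle^{k_0}\mathcal I\,du\le C_g\rho^{d-\kappa}+\rho^{-\kappa}\Big(\int\langle u\rangle^{2k_0}\mathcal I\,du\Big)^{1/2}\Big(\int\mathcal I\,du\Big)^{1/2}.$$

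The first integral on the right is at most $C_g$, by the choice of $p$. Letting $t\downarrow0$ and then $\rho\downarrow0$ proves the claim.

*Step 4: absorption.* Combining (3.4) and (3.5), we obtain

$$D\le CD_0+\Big(C\varepsilon+C_g\sqrt T+C_g\sup_{t\le T}\|\mathcal I(t)\|_{k_0,t}\Big)D.$$

Choose $\varepsilon$, independently of $g$, so that $C\varepsilon\le1/4$. Then choose $T$ so that the other two terms in parentheses add up to at most $1/4$. This gives $D\le2CD_0$. ∎

**Proof of Corollary 1.2.** Let $q=d/(d-\kappa)$. Hölder's inequality in Lorentz spaces gives $|\cdot|^{-\kappa}\star|f|\le C\|f\|_{L^{q,1}}$. When $\kappa=0$, read $L^{1,1}=L^1$.

Given $\eta\in(0,1)$, choose $0\le H_1\in C_c^\infty$ with $\|H-H_1\|_{L^{q,1}}\le\eta$. Put

$$g=\langle v\rangle^{-k}H_1(v-V(x)),\qquad h=\langle v\rangle^{-k}|H-H_1|(v-V(x)).$$

Then $g\in\mathcal D$, and $\|g\|_k\le N:=C(1+\|H\|_{L^{q,1}})$ independently of $\eta$. Fix $\tau\le1$ with $\tau\operatorname{Lip}V\le1/2$. For $t\le\tau$, the maps $v\mapsto v-V(x-tv)$ are uniformly bi-Lipschitz. Hence $[h]_{k,\tau}\le C\eta$ by Lemma 2.1(c). So (1.3) holds for arbitrarily small $\varepsilon$ with the same $N$.

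Theorem 1.1(i) gives a solution $F$ on some interval $(0,T]$ with $T\le\tau$. Let $G\in\mathcal S_{T'}(L)$ have the same trace, where we may assume $L\ge L_0$. Theorem 1.1(ii), applied with a new $\eta$, shows that $F=G$ for short times.

Suppose that $F=G$ up to a time $t_1\in(0,T')$. For small $T_1$ we have $A[F](t_1+\cdot)\in\mathfrak C_{T_1}(\Lambda,\delta_0)$, because $b[F]$ and $c[F]$ obey time-independent bounds after $t_1$. Let $D$ be the supremum of $\|w(t)\|_{k_0,t}$ over $(t_1,t_1+T_1]$, where $w=F-G$.

Since $[F_0]_{k,T}<\infty$, Lemma 3.1 applies on all of $(0,T']$. With time measured from $t_1$, and with constants depending on $t_1$, it gives

$$J^\sharp(s)\le C\sqrt{T_1}\,D\,\langle v\rangle^{m_1}\mathsf P_{t_1+s}F_0.$$

By (2.7), $|w(t_1+t)|\le C\sqrt{T_1}\,D\,\langle v\rangle^{m_1+m_2}\mathsf P_{t_1+t}F_0$. Thus $D\le C\sqrt{T_1}\,D$, and $D=0$ for small $T_1$. By continuity, $F=G$ on all of $(0,T']$. ∎

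### 3.4 Continuation near a Maxwellian

We quote [CNY, Corollary 1.3], for the Landau equation and with $N_0=10d$. For the weights in our Corollary 1.3, if $\mu+f_1\ge0$ and $\|f_1\|_{\rm cr}$ is small enough, then (1.1) has a global nonnegative solution $\mu+f$ with datum $\mu+f_1$, and

$$\|\langle v\rangle^{\varkappa_2/2}f(t)\|_{L^\infty}\le Ct^{-d/2}\|f_1\|_{\rm cr}\qquad(t\ge1).$$

**Proof of Corollary 1.3.** Apply Theorem 1.1 with $g$ a fixed truncation of $\mu$ at large velocity and $h=|f_0|+\mu-g$. For small $\varepsilon_1$, this gives a solution on an interval $(0,T]$ independent of $f_0$, with $A[F]\in\mathfrak C_T(\Lambda,\delta_0)$. Since $\mu$ is stationary, $f=F-\mu$ solves (2.2) with $A=A[F]$ and $J=A[f]\nabla\mu-b[f]\mu$.

For $R\ge1$, let $W(x)=\min\{\langle x\rangle,R\}^{\varkappa_1}$ and

$$E=\sup_{t\le T,\ x,\ v}\sqrt t\,W(x)\big(|A[f]|+|b[f]|\big)<\infty.$$

Because $|x-x'|\le\varrho_t(z,z')+|v'|$, we have, uniformly in $R$,

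$$W(x)\,\mathsf P_t(z,z')\le C\mathsf P_t(z,z')\,W(x')\langle v'\rangle^{\varkappa_1}.$$

Also $WJ^\sharp\le C_jE\langle v\rangle^{-j}$ for every $j$. Hence (2.7) gives

$$W|f(t)|\le C\langle v\rangle^{m+\varkappa_1}\mathsf P_t\big(\langle x\rangle^{\varkappa_1}|f_0|\big)+CE\langle v\rangle^{-k-d-1}.$$

Lemmas 2.1(c) and 2.2 now give $E\le C\varepsilon_1+C\sqrt T\,E$. After a fixed reduction of $T$, we get $E\le C\varepsilon_1$. Letting $R\to\infty$, we conclude that

$$\|f(T)\|_{\rm cr}\le C\big\|\langle x\rangle^{\varkappa_1}\langle v\rangle^{\varkappa_1+\varkappa_2}f(T)\big\|_{L^\infty}\le CT^{-\nu}\varepsilon_1.$$

For small $\varepsilon_1$, the quoted result applies to $f_1=f(T)$. It continues $F$ to all later times with the stated decay. ∎

## References

[AGS] Alonso, R., Gualdani, M. P., and Sun, W., *The $\mathcal M$-operator and uniqueness of nonlinear kinetic equations.* arXiv:2506.20775.

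[AIN] Auscher, P., Imbert, C., and Niebel, L., *Fundamental solutions to Kolmogorov–Fokker–Planck equations with rough coefficients: existence, uniqueness, upper estimates.* SIAM J. Math. Anal. 57 (2025).

[CSS] Cameron, S., Silvestre, L., and Snelson, S., *Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials.* Ann. Inst. H. Poincaré C 35 (2018).

[CM] Carrapatoso, K., and Mischler, S., *Landau equation for very soft and Coulomb potentials near Maxwellians.* Ann. PDE 3 (2017).

[CNY] Chen, K., Nguyen, Q.-H., and Yang, T., *Scaling-critical theory for the Boltzmann and Landau equations.* arXiv:2509.14845.

[DL] DiPerna, R. J., and Lions, P.-L., *Global weak solutions of Vlasov–Maxwell systems.* Comm. Pure Appl. Math. 42 (1989).

[DLSS] Duan, R., Liu, S., Sakamoto, S., and Strain, R. M., *Global mild solutions of the Landau and non-cutoff Boltzmann equations.* Comm. Pure Appl. Math. 74 (2021).

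[F] Fournier, N., *Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential.* Comm. Math. Phys. 299 (2010).

[GGL] Golding, W., Gualdani, M., and Loher, A., *Global smooth solutions to the Landau–Coulomb equation in $L^{3/2}$.* Arch. Ration. Mech. Anal. 249 (2025).

[GIMV] Golse, F., Imbert, C., Mouhot, C., and Vasseur, A. F., *Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation.* Ann. Sc. Norm. Super. Pisa 19 (2019).

[GM] Guerand, J., and Mouhot, C., *Quantitative De Giorgi methods in kinetic theory.* J. Éc. polytech. Math. 9 (2022); arXiv:2103.09646.

[Guo] Guo, Y., *The Landau equation in a periodic box.* Comm. Math. Phys. 231 (2002).

[HJL] He, L.-B., Ji, J., and Luo, Y., *Existence, uniqueness and smoothing estimates for spatially homogeneous Landau–Coulomb equation in $H^{-1/2}$ space with polynomial tail.* arXiv:2412.07287.

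[HST] Henderson, C., Snelson, S., and Tarfulea, A., *Local solutions of the Landau equation with rough, slowly decaying initial data.* Ann. Inst. H. Poincaré C 37 (2020).

[HW] Henderson, C., and Wang, W., *Kinetic Schauder estimates with time-irregular coefficients and uniqueness for the Landau equation.* arXiv:2205.12930.

[H] Hörmander, L., *Hypoelliptic second order differential equations.* Acta Math. 119 (1967).

[K] Kato, T., *Strong $L^p$-solutions of the Navier–Stokes equation in $\mathbb R^m$, with applications to weak solutions.* Math. Z. 187 (1984).

[KT] Koch, H., and Tataru, D., *Well-posedness for the Navier–Stokes equations.* Adv. Math. 157 (2001).

[LP] Lanconelli, A., and Pascucci, A., *Nash estimates and upper bounds for non-homogeneous Kolmogorov equations.* Potential Anal. 47 (2017).

[S] Silvestre, L., *Upper bounds for parabolic equations and the Landau equation.* J. Differential Equations 262 (2017).

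[W] Wang, W., *Weak–strong uniqueness for the Landau equation.* arXiv:2611.27178.
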